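# Countable Lebesgue spectrum for Kochergin flows with arbitrary exponent, slope and genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fayad, Forni and Kanigowski proved that the special flow over a rotation, under a roof with one symmetric singularity $|x|^{-\gamma}$, has countable Lebesgue spectrum if $\gamma>0.999$ and the rotation number satisfies a Diophantine condition. We prove this for every $\gamma\in(0,1)$ and every irrational rotation, without symmetry. The result extends to every aperiodic interval exchange when the singularities have equal or sufficiently close exponents, and to almost every interval exchange as soon as one power singularity is present.

## 1. Introduction

### Setting

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\Sigma\subset\mathbb T$ be finite and nonempty, and put $d(x)=\operatorname{dist}(x,\Sigma)$. Let $T$ be an *interval exchange*: a bijection of $\mathbb T$ that is a rotation on each component of $\mathbb T\setminus\Sigma$. We call $T$ *aperiodic* if no periodic orbit avoids $\Sigma$.

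A *roof* is a function $\varphi\in C^2(\mathbb T\setminus\Sigma)$ with $c_0:=\inf\varphi>0$. The special flow moves points of $M=\{(x,s):0\le s<\varphi(x)\}$ upward at unit speed, with $(x,\varphi(x))$ identified with $(Tx,0)$. Let $U_t$ be its Koopman group on $L^2(M)$.

The flow has *countable Lebesgue spectrum* if, on the orthogonal complement of the invariant functions, $U_t$ has Lebesgue spectral type with infinite multiplicity almost everywhere. When $T$ is ergodic, for example an irrational rotation, the invariant functions are the constants.

### Previous results

Kochergin [Ko] proved mixing for flows with power singularities. Fayad [Fa] proved polynomial decay of correlations for a class of them. The spectral type was determined in the following case.

**Theorem (Fayad–Forni–Kanigowski [FFK]).** *Let $T$ be the rotation by $\alpha$ and let $\Sigma=\{0\}$. Suppose $\varphi(x)\sim C|x|^{-\gamma}$ on both sides of $0$, with the corresponding asymptotics for $\varphi'$ and $\varphi''$. If $0.999<\gamma<1$ and $|\alpha-p/q|\ge c/(q^2\log^{1+\xi}q)$ for some $\xi<1/10$, then the flow has countable Lebesgue spectrum.*

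To my knowledge this is still the strongest result on the spectral type of these flows. Later work concerns multiple mixing [KR], weak mixing [KOZ], and singular spectrum for symmetric logarithmic singularities [FKU]. The proof in [FFK] rests on square-integrable correlations, and its authors note that it requires $\gamma>1/2$. Their Question 1 asks whether Kochergin flows always have countable Lebesgue spectrum. It names three cases to treat: smaller exponents, several singularities, and general interval exchanges.

### New results

Assume that on each side of each $p\in\Sigma$, either $\varphi''$ is bounded near $p$, or $\varphi''\asymp d^{-2-a}$ near $p$ for some exponent $a\in[0,1)$. Thus $a>0$ is a power singularity $\varphi\asymp d^{-a}$, and $a=0$ is a logarithmic one. Let $\gamma(p)$ be the larger of the two exponents at $p$, where a side with bounded $\varphi''$ counts as $0$. Put $\gamma_-=\min_p\gamma(p)$ and $\gamma_+=\max_p\gamma(p)$.

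**Theorem 1.** *The special flow has countable Lebesgue spectrum in each of the following cases.*

*(a) $T$ is aperiodic and $\gamma_->\gamma_+/(1+\gamma_+)$. This inequality holds whenever $\gamma_-=\gamma_+>0$, and whenever $\gamma_-\ge1/2$.*

*(b) $T$ is of Roth type in the sense of [MMY], and $\gamma_+>0$. For each irreducible permutation, almost every interval exchange is of Roth type.*

In the setting of [FFK], part (a) covers **every irrational $\alpha$ and every $\gamma\in(0,1)$**. The singularity may be asymmetric or even one-sided. In (b), the hypothesis $\gamma_+>0$ cannot be dropped, by [FKU].

Say that a saddle of an area-preserving flow has *degree $m$* if, in some smooth coordinates, its local Hamiltonian is a homogeneous polynomial of degree $m$ with an isolated critical point. Examples are $\operatorname{Im}(x+iy)^m$ and Kochergin's stopping points $y(x^2+y^2)^l$. For the latter, [FFK] requires $l\ge1000$.

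**Corollary 2.** *Consider a smooth area-preserving flow without saddle connections on a closed connected orientable surface. Suppose its fixed points are saddles of degrees $m_1,\dots,m_k$, with $k\ge1$. The flow has countable Lebesgue spectrum if all $m_i\ge4$, or if all $m_i=3$. The same holds if some $m_i\ge3$ and the return map to a transversal segment is of Roth type.*

The part of Question 1 not settled here is that of widely different exponents over a null set of interval exchanges. Purely logarithmic roofs are not treated.

### Method

We estimate spectral densities in $L^1$. Open holes of radius about $r$ around $\Sigma$, and let $Q_r$ be the spectral density of the resulting open system. We show that $Q_r-Q_{2r}=O(r^c)$ in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$.

For this we cut the observable into flow boxes of width about $r$ and height $h\approx r^{-1/(1+\gamma)}$, which are essentially unsheared. The contribution of a box is essentially a product of a trigonometric sum along the box and an oscillatory integral over its base. We bound each factor in $L^2$. Up to small losses, the total is
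$$r^{-1}h^{-1/2}r^{(1+\gamma)/2}=r^{\gamma^2/(2+2\gamma)},$$
which is small for every $\gamma>0$.

The use of convexity of Birkhoff sums goes back to [Ko]. The multiplicity argument uses the thin flow boxes of [FU, FFK] and the rank criterion of [FFK], combined with an average over the position of the box.

## 2. The general theorem and elementary facts about orbits

Write $x_j=T^jx$. Define Birkhoff sums for $n\in\mathbb Z$ by $\varphi_0=0$ and $\varphi_{n+1}(x)=\varphi_n(x)+\varphi(x_n)$, and likewise for the function $\omega$ below. We fix an arbitrary compact set $K\subset\mathbb R\setminus\{0\}$. Implied constants may depend on $T$, $\varphi$, the exponents and $K$.

**Theorem 3.** *Let $T$ be aperiodic, $0<\gamma<1$, and $\gamma/(1+\gamma)<\beta\le\gamma$. Suppose that, for some $C_0\ge0$, the function $\omega=\varphi''+C_0$ satisfies*
$$1\le\omega\lesssim d^{-2-\gamma},\qquad \omega(y)\asymp\omega(x)\ \text{ whenever } |y-x|\le d(x)/2. \tag{R}$$
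*Suppose also that one of the following holds.*

*(A) Every point of $\Sigma$ has a one-sided neighbourhood on which $\omega\gtrsim d^{-2-\beta}$.*

*(B) $\omega_n\gtrsim n^{2+\beta}$ for all $n\ge1$, wherever $\omega_n$ is defined.*

*Then the flow has countable Lebesgue spectrum.*

Sections 2–5 prove this theorem. Note that (R) implies $|\varphi'|\lesssim d^{-1-\gamma}$.

We may assume $0\in\Sigma$, and we regard points of $\mathbb T\setminus\Sigma$ as real numbers in $(0,1)$. For $n\in\mathbb Z$ put
$$D_n(x)=\min\{d(x_j): j\text{ between }0\text{ and }n\text{ inclusive}\}.$$
Then $D_{-n}(x_n)=D_n(x)$. We will also use the identity
$$\sum_{0\le j<k}(x_{j+q}-x_j)=\sum_{0\le j<q}(x_{j+k}-x_j). \tag{1}$$

**Lemma 4.**

*(a) If $|v|<D_n(x)$, then $T^j(x+v)=x_j+v$ for all $j$ between $0$ and $n$. Hence $D_n$ is $1$-Lipschitz. If $n\ge1$ and $|v|\le D_n(x)/2$, then $\omega_n(x+v)\asymp\omega_n(x)$.*

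*(b) Let $0\le a<a+k\le n$, and suppose $\theta=x_{a+k}-x_a$ satisfies $|\theta|<D_n(x)$. Then $\theta\ne0$ and $x_{j+k}=x_j+\theta$ for $0\le j\le n$. In particular $\lfloor n/k\rfloor|\theta|<1$.*

*(c) For each $s>0$, we have $D_n\le s$ everywhere once $|n|$ is large.*

*(d) Suppose the orbit of $z$ avoids $\Sigma$. There are arbitrarily small $r\in2^{-\mathbb N}$ such that no $n\ge1$ satisfies both $D_n(z)>r/2$ and $|z_n-z|<r/8$.*

*Proof.* (a) The open intervals of radius $D_n(x)$ about the points $x_j$ avoid $\Sigma$, and $T$ translates each onto the next. The last assertion follows from (R).

(b) By (a), $T^a(x+\theta)=x_{a+k}$, so $x_k=x+\theta$. Now apply (a) again. Aperiodicity gives $\theta\neq0$.

(c) Suppose $n\ge\lceil1/s\rceil$ and $D_n(x)>s$. By the pigeonhole principle, (b) applies with some $k\le\lceil1/s\rceil$. For such $k$, the nonzero number $\theta=x_k-x$ lies in a finite set depending only on $s$ and $T$. So $\lfloor n/k\rfloor|\theta|<1$ bounds $n$. Negative $n$ follow by symmetry.

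(d) Suppose such an integer $n(r)$ exists for every small dyadic $r$. Let $q=n(r)$ and $k=n(r/2)$. Then $D_{\max(q,k)}(z)>r/4$, so (b) and (1) give $(z_q-z)/q=(z_k-z)/k$. Thus $(z_{n(r)}-z)/n(r)$ is a nonzero constant. But its absolute value is less than $r/8$ for all small $r$, a contradiction. ∎

## 3. Oscillatory sums

We use the classical upper Ingham inequality. If the real numbers $t_j$ are $c_0$-separated, then
$$\Big\|\sum_j b_je^{-i\tau t_j}\Big\|_{L^2(K)}^2\lesssim\sum_j|b_j|^2. \tag{2}$$
To see this, take a smooth $\psi$ supported in an interval of length less than $c_0$, with $|\hat\psi|\ge1$ on $K$. Then apply Plancherel's theorem to $\sum b_j\psi(t-t_j)$. Here $\hat\psi(\tau)=\int\psi(t)e^{-i\tau t}dt$.

**Lemma 5.** *Let $I$ be a compact interval of length at most $\rho$. Let $\phi_n\in C^2(I)$ be finitely many real functions with $\phi_n-\phi_m\ge c_0$ for $n>m$. Let $a_n$ be Lipschitz functions with $|a_n|+\rho|a_n'|\le A_n$. Put*
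$$\mathcal I(\tau)=\sum_n\int_I a_ne^{-i\tau\phi_n}\,dx.$$

*(i) If $\phi_n''\asymp\Lambda_n>0$ on $I$, then $\|\mathcal I\|_{L^2(K)}^2\lesssim\sum A_n^2/\Lambda_n$.*

*(ii) If $|\phi_n'|\ge V_n>0$ and $|\phi_n''|\le\Lambda_n$ on $I$, then $\|\mathcal I\|_{L^2(K)}^2\lesssim\sum A_n^2(V_n^{-1}+\rho\Lambda_nV_n^{-2})^2$.*

*Proof.* (i) Split the $n$-th integral at the minimum point of $\phi_n$ on $I$. By symmetry it suffices to treat the right-hand pieces.

Let $v$ be the right endpoint of $I$. Put $m_n=\min_I\phi_n$ and $\ell_n=\phi_n(v)-m_n$. Both sequences $(m_n)$ and $(m_n+\ell_n)$ are $c_0$-separated. The substitution $t=\phi_n(x)-m_n$ turns the $n$-th piece into
$$e^{-i\tau m_n}\int_0^{\ell_n}F_n(t)e^{-i\tau t}\,dt,\qquad F_n=a_n/\phi_n'.$$
On this piece, integrating $((\phi_n')^2)'\gtrsim\Lambda_n\phi_n'$ gives $(\phi_n')^2\gtrsim\Lambda_nt$. Convexity gives $t\le\rho\phi_n'$. Also
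$$\frac{dF_n}{dt}=\frac{a_n'}{(\phi_n')^2}-\frac{a_n\phi_n''}{(\phi_n')^3}.$$
With $\delta_n=A_n\Lambda_n^{-1/2}$, it follows that
$$|F_n(t)|\lesssim\delta_nt^{-1/2},\qquad |F_n'(t)|\lesssim\delta_nt^{-3/2}.$$
Leave the integral over $t\le1$ as it is. If $\ell_n>1$, write the remainder as
$$\frac1{i\tau}\Big(F_n(1)e^{-i\tau}-F_n(\ell_n)e^{-i\tau\ell_n}+\int_1^{\ell_n}F_n'(t)e^{-i\tau t}dt\Big).$$
Now multiply by $e^{-i\tau m_n}$ and sum over $n$. Minkowski's inequality in $t$, together with (2), bounds the $L^2(K)$ norm by a constant times
$$\Big(\sum\delta_n^2\Big)^{1/2}\Big(\int_0^1t^{-1/2}dt+2+\int_1^\infty t^{-3/2}dt\Big).$$

(ii) The functions $b_n=a_n/\phi_n'$ satisfy $|b_n|+\rho|b_n'|\le A_n(V_n^{-1}+\rho\Lambda_nV_n^{-2})$. Integrate by parts once. Then apply (2) at the two endpoints and at each point of the remaining integral. ∎

## 4. Truncated spectral densities

Let $\kappa(t)=\int_1^2\mathbf 1_{\{t>s\}}ds$. This function is $1$-Lipschitz, vanishes for $t\le1$, and equals $1$ for $t\ge2$. For bounded $f,g$ on $\mathbb T$, define
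$$Q_r(f,g)(\tau)=\sum_{n\in\mathbb Z}\int_{\mathbb T}\kappa\big(D_n(x)/r\big)f(x_n)\overline{g(x)}\,e^{-i\tau\varphi_n(x)}dx.$$
The sum is finite by Lemma 4(c).

**Lemma 6.** *$\|Q_r(f,g)\|_{L^1(K)}\lesssim\|f\|_2\|g\|_2$, uniformly in $r$.*

*Proof.* $Q_r$ is the average over $s\in[r,2r]$ of the same expression with weight $\mathbf 1_{\{D_n>s\}}$. Fix $s$. The set $\{d>s\}$ is partitioned into finite maximal orbit segments $x_0,\dots,x_{H(x)-1}$, whose starting points form the set $E=\{x:d(x)>s\ge d(x_{-1})\}$. The expression equals $\int_EP_f\overline{P_g}\,dx$, where
$$P_f(x,\tau)=\sum_{0\le j<H(x)}f(x_j)e^{-i\tau\varphi_j(x)}.$$
By (2), $\int_E\int_K|P_f|^2d\tau\,dx\lesssim\|f\|_2^2$. Apply Cauchy–Schwarz. ∎

For $f\in C^1(\mathbb T)$ and a given $r$, put
$$f^*(x)=\sup_{|v|\le r}\big(|f(x+v)|+r|f'(x+v)|\big).$$
Call a measurable family $(f_z)_{z\in\mathbb T}$ in $C^1(\mathbb T)$ *$r$-normalized* if $\int f_z^*(x)^2dz\le1$ for every $x$. Such a family is also $r'$-normalized for all $r'\le r$.

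The main estimate is the following.

**Proposition 7.** *There is $c>0$ such that, for all small $r$ and all $r$-normalized families $(f_z)$ and $(g_z)$,*
$$\int\|Q_r(f_z,g_z)-Q_{2r}(f_z,g_z)\|_{L^1(K)}\,dz\lesssim r^c.$$

We first show that it implies Theorem 3.

### Absolute continuity

Let $f,g\in C^1(\mathbb T)$. Apply Proposition 7 to constant families. As $r\to0$ through dyadic values, $Q_r(f,g)$ converges in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$ to a function $Q(f,g)$.

Take a real nonzero $\psi\in C_c^\infty(0,c_0)$, and set $F(x,s)=f(x)\psi(s)$ and $G(x,s)=g(x)\psi(s)$. With $\Psi(t)=\int\psi(s+t)\psi(s)ds$, we have
$$\langle U_tF,G\rangle=\sum_n\int f(x_n)\overline{g(x)}\,\Psi(t-\varphi_n(x))\,dx.$$
Inserting the weights $\kappa(D_n/r)$ on the right gives
$$\frac1{2\pi}\int e^{it\tau}|\hat\psi(\tau)|^2Q_r(f,g)(\tau)\,d\tau.$$
For each $(x,t)$, only a bounded number of $n$ contribute. So these functions of $t$ converge boundedly to $\langle U_tF,G\rangle$, hence also as tempered distributions. Therefore, on $\mathbb R\setminus\{0\}$, the spectral measure of the pair $F,G$ is
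$$\frac1{2\pi}|\hat\psi(\tau)|^2\,Q(f,g)(\tau)\,d\tau. \tag{3}$$
The functions $F$ and their images under the flow span a dense subspace of $L^2(M)$. The spectral projection onto $\{0\}$ is the projection onto the invariant functions. So the spectrum on their orthogonal complement is absolutely continuous.

### Infinite multiplicity almost everywhere

Write that complement as $\int^\oplus\mathcal H_\tau\,d\tau$, with $U_t$ acting as $e^{it\tau}$. The density in (3) is the inner product in $\mathcal H_\tau$ of the components of $F$ and $G$. Also $\hat\psi\ne0$ almost everywhere. Hence any matrix $(Q(g^i,g^j)(\tau))_{i,j}$ has rank at most $\dim\mathcal H_\tau$ for almost every $\tau$.

Fix $N$ and choose $L^2$-orthonormal functions $\zeta_1,\dots,\zeta_N\in C_c^1(-\frac1{16},\frac1{16})$. Define bumps on $\mathbb T$ by
$$g^i_{z,r}(x)=r^{-1/2}\zeta_i\big((x-z)/r\big).$$
Up to a factor independent of $r$, each family $(g^i_{z,r})_z$ is $r$-normalized. Summing Proposition 7 over the dyadic scales below $r$ gives
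$$\int\|(Q-Q_r)(g^i_{z,r},g^j_{z,r})\|_{L^1(K)}\,dz\le C_Nr^c.$$
This bound is summable over dyadic $r$. So for almost every $z$, the integrands tend to $0$ as $r\to0$. Fix such a $z$ whose orbit avoids $\Sigma$.

Let $r$ be a small scale given by Lemma 4(d). Suppose that $x$ and $x_n$, with $n\ge1$, both lie within $r/16$ of $z$, and that $D_n(x)>r$. Lemma 4(a) then gives $D_n(z)>r/2$ and $|z_n-z|=|x_n-x|<r/8$, which is excluded. Negative $n$ are excluded by exchanging $x$ and $x_n$. Only $n=0$ remains, and its weight is $1$ near $z$. Thus
$$Q_r(g^i_{z,r},g^j_{z,r})=\delta_{ij}.$$
Along these scales, the matrices $(Q(g^i_{z,r},g^j_{z,r}))_{i,j}$ converge to the identity in $L^1(K)$. Along a subsequence they converge almost everywhere on $K$. Hence $\dim\mathcal H_\tau\ge N$ almost everywhere on $K$. Since $N$ and $K$ are arbitrary, Theorem 3 follows.

## 5. Proof of Proposition 7

Put $\varepsilon=\frac1{10}\big(\beta-\frac{\gamma}{1+\gamma}\big)$, so that $0<\varepsilon<1/20$. Define
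$$L=\lfloor r^{-1+\varepsilon}\rfloor,\quad h=\lfloor r^{-1/(1+\gamma)+\varepsilon}\rfloor,\quad \rho=\lceil r^{-1-\varepsilon}\rceil^{-1},\quad \Gamma=r^{-1-\beta+3\varepsilon}.$$
Note that $h\le L$. Throughout, $r$ is sufficiently small.

The form $\Delta=Q_r-Q_{2r}$ has weights
$$w_n=\kappa(D_n/r)-\kappa(D_n/2r).$$
These are $O(1/r)$-Lipschitz and vanish unless $r<D_n<4r$.

### Step 1. Removing exceptional points

Let $\mathcal B=\mathcal B_1\cup\mathcal B_2\cup\mathcal B_3$, defined as follows.

- $\mathcal B_1$ is the set of $x$ with $d(x_j)\le4r$ for some $|j|\le2L$.
- $\mathcal B_2$ is the set of $x\notin\mathcal B_1$ with $\sum_{0\le j<h}d(x_j)^{-1-\gamma}>1/r$.
- $\mathcal B_3$ is the set of $x$ for which there is a least $q\ge1$ with $|x_q-x|<r/4$, and this $q$ satisfies
$$D_q(x)>r/2,\qquad \varphi_q''\ge1/\rho\ \text{ on }[x-r/4,x+r/4],\qquad |\varphi_q'(x)|\le1.$$

We bound the measures of their $2\rho$-neighbourhoods.

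For $\mathcal B_1$, Lemma 4(a) shows that the neighbourhood lies in the set defined in the same way with $5r$. Its measure is $O(Lr)=O(r^\varepsilon)$.

On the neighbourhood of $\mathcal B_2$, the defining sum exceeds $1/(2r)$. Take $s=1/(1+\gamma)-\varepsilon/2$. The map $t\mapsto t^s$ is subadditive and $d^{-(1+\gamma)s}$ is integrable. Markov's inequality gives measure $O(hr^s)=O(r^{\varepsilon/2})$.

Two points of $\mathcal B_3$ within distance $r/4$ have the same $q$, by Lemma 4(a). By the mean value theorem for $\varphi_q'$, they are then within distance $2\rho$. So $\mathcal B_3$ is covered by $O(1/r)$ intervals of length $2\rho$, and its neighbourhood has measure $O(r^\varepsilon)$.

Now define
$$\chi=\kappa\big(\operatorname{dist}(\cdot,\mathcal B)/\rho\big),\qquad \eta=\frac1h\sum_{0\le j<h}\chi\circ T^{-j}.$$
Then $\|1-\eta\|_2\le\|1-\chi\|_2\lesssim r^{\varepsilon/4}$. Moreover,
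$$\eta(y)\ne0\ \Longrightarrow\ d(y_j)>4r\ \text{ for }|j|\le L. \tag{4}$$
By (4) and Lemma 4(a), $\eta$ is $\rho^{-1}$-Lipschitz, as is $\chi$.

Lemma 6 and Cauchy–Schwarz in $z$ give
$$\int\|\Delta(f_z,g_z)-\Delta(\eta f_z,\eta g_z)\|_{L^1(K)}dz\lesssim\|1-\eta\|_2\lesssim r^{\varepsilon/4}. \tag{5}$$

### Step 2. Factorization

We suppress $z$ until Step 4. In $\Delta(\eta f,\eta g)$, the term $n=0$ vanishes by (4). The sum over $n<0$ is the complex conjugate of the sum over $n>0$ with $f$ and $g$ exchanged. So it suffices to estimate
$$S(\tau)=\sum_{m\ge1}\int w_m(y)\,(\eta f)(y_m)\,\overline{(\eta g)(y)}\,e^{-i\tau\varphi_m(y)}dy.$$
Expand the factor $\eta(y)$. In its $j$-th term substitute $y=x_j$ and $n=m+j$. If $\chi(x)\neq0$, then $x\notin\mathcal B_1$. Hence $w_m(x_j)=w_{m+j}(x)$, and $w_n(x)=0$ for $0\le n\le2L$. We obtain the exact identity
$$S(\tau)=\int_{\mathbb T}\overline{B(x,\tau)}\,W(x,\tau)\,dx,$$
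where
$$B(x,\tau)=\frac{\chi(x)}h\sum_{0\le j<h}g(x_j)e^{-i\tau\varphi_j(x)},\qquad W(x,\tau)=\sum_{n\ge1}w_n(x)(\eta f)(x_n)e^{-i\tau\varphi_n(x)}.$$

Partition $\mathbb T$ into intervals $J=[u,u+\rho]$. Only those on which $\chi\not\equiv0$ contribute, and they are disjoint from $\mathcal B$. Fix one of them, and write $u_j=T^ju$.

For $j<h$, the map $T^j$ is a translation on $J$, and $|\varphi_j'|\lesssim1/r\le 1/\rho$ there. So (2) gives, for $x\in J$ (almost everywhere for the derivative),
$$\|B(x,\cdot)\|_{L^2(K)}+\rho\|\partial_xB(x,\cdot)\|_{L^2(K)}\lesssim\frac1h\Big(\sum_{j<h}g^*(u_j)^2\Big)^{1/2}. \tag{6}$$

### Step 3. The oscillatory factor

**Lemma 8.** *There are numbers $e_n\ge0$, depending on $J$ but not on $f$, with $\sum e_n\lesssim\Gamma^{-1}\log(1/r)$, such that for every interval $I\subset J$,*
$$\Big\|\int_IW(x,\cdot)\,dx\Big\|_{L^2(K)}^2\lesssim\sum_ne_nf^*(u_n)^2.$$

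*Proof.* Let $\mathcal N$ be the finite set of $n\ge1$ such that $w_n(\xi)\eta(\xi_n)\ne0$ for some $\xi\in J$. Put $e_n=0$ for $n\notin\mathcal N$. For $n\in\mathcal N$ and such a point $\xi$, we have $n>2L$ and
$$r<D_n(\xi)<4r,\qquad d(\xi_j)>4r\ \text{ for }j\in[0,L]\cup[n-L,n]. \tag{7}$$
By Lemma 4(a), on $J$ the maps $T^j$ with $0\le j\le n$ are translations, $D_n>r/2$, and $\omega_n\asymp\omega_n(\xi)$. The amplitude $a_n=w_n\cdot(\eta f)\circ T^n$ satisfies
$$|a_n|+\rho|a_n'|\lesssim f^*(u_n)\quad\text{on }J.$$
We will apply Lemma 5 with $\phi_n=\varphi_n$, recalling that $\varphi_n''=\omega_n-C_0n$.

Under (B), $\varphi_n''\asymp\omega_n(\xi)\gtrsim n^{2+\beta}$ on $J$. Lemma 5(i) allows $e_n=n^{-2-\beta}$, and $\sum e_n\lesssim L^{-1-\beta}\lesssim\Gamma^{-1}$. This proves the lemma in that case.

From now on assume (A).

*A lower bound for the curvature.* We claim that
$$\omega_n(\xi)\gtrsim n\Gamma\qquad(n\in\mathcal N). \tag{8}$$

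For a pair of indices $(a,a+k)$, let $Y$ be the interval with endpoints $\xi_a$ and $\xi_{a+k}$. Say that the pair *splits at time $j\ge a$* if $T^{j-a}Y$ is the first iterate of $Y$ that meets $\Sigma$. For $a\le i<j$, the points $\xi_i$ and $\xi_{i+k}$ lie in the same component of $\mathbb T\setminus\Sigma$, and their difference does not depend on $i$. If $j+k\le n$, then $\xi_j$ and $\xi_{j+k}$ lie on opposite sides of a point of $\Sigma$. For short $Y$, hypothesis (A) then gives
$$\omega(\xi_j)+\omega(\xi_{j+k})\gtrsim|Y|^{-2-\beta}. \tag{9}$$

We first observe:

> $(*)$ Every pair with $0\le a<a+k\le L$ splits at some time $j<n-k$.

Suppose not. Then for each $i\in[a,a+k)$, the points $\xi_i,\xi_{i+k},\dots$ with index less than $n$ form an arithmetic progression in one component of $\mathbb T\setminus\Sigma$. By (7), $d>4r$ at its first and last terms. Since $d$ is concave on each component, $d>4r$ at all its terms. Thus $D_n(\xi)>4r$, contradicting (7).

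Two of $\xi_0,\dots,\xi_L$ are within $1/L$ of each other. So $(*)$ and (9) give $\omega_n(\xi)\gtrsim L^{2+\beta}$. Since $rL^{2+\beta}\gtrsim\Gamma$, this proves (8) for $n\le100/r$.

Now let $n>100/r$. Let $q\ge1$ be least with $|\xi_q-\xi|<r/4$, and put $\theta=\xi_q-\xi$. By the pigeonhole principle and Lemma 4(b),
$$q\le5/r,\qquad \xi_{j+q}=\xi_j+\theta\ \ (0\le j\le n),\qquad n\le\frac{10}{r|\theta|}. \tag{10}$$
The pair $(0,q)$ does not split before time $n$, so $q>L$ by $(*)$. Since $x_j-x=\xi_j-\xi$ for $x\in J$ and $0\le j\le n$, the numbers $q$ and $\theta$ depend only on $J$.

Take $0\le i\le n-2q$. Among $\xi_i,\dots,\xi_{i+q-1}$, two points $\xi_a,\xi_{a+k}$ with $0<k<q$ are within $2/q$ of each other. This pair splits before time $a+q$. Otherwise (1), applied at $\xi_a$, would give $q(\xi_{a+k}-\xi_a)=k\theta$. Lemma 4(b) would then give $|\xi_k-\xi|<r/4$, contradicting the minimality of $q$.

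By (9), therefore,
$$\omega_{2q}(\xi_i)\gtrsim q^{2+\beta}. \tag{11}$$
Summing over disjoint blocks of length $2q$ gives $\omega_n(\xi)\gtrsim nq^{1+\beta}\gtrsim n\Gamma$. This proves (8).

Consequently $\varphi_n''\asymp\omega_n(\xi)\gtrsim n\Gamma$ on $J$. On any subset of $\mathcal N$, Lemma 5(i) therefore allows
$$e_n=(n\Gamma)^{-1}. \tag{12}$$
If every $n\in\mathcal N$ is at most $100/r$, we are done.

*Long, nearly periodic segments.* Otherwise $q$ and $\theta$ are defined. Since $|\theta|$ may be arbitrarily small, (12) alone does not suffice. Put
$$\mathcal N'=\{n\in\mathcal N: r^{-10}\le n\le r^5/|\theta|\}.$$
By (10), each $n\in\mathcal N\setminus\mathcal N'$ lies in $[1,r^{-10}]$ or in $[r^5/|\theta|,10/(r|\theta|)]$. On these ranges $\sum1/n\lesssim\log(1/r)$, so we use (12) there.

We show that the phases with $n\in\mathcal N'$ have no stationary point on $J$. We have $\omega_{2q}(\xi)=\omega_q(\xi)+\omega_q(\xi+\theta)\asymp\omega_q(\xi)$. By (11) and Lemma 4(a), for $|y-\xi|\le r/2$,
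$$\varphi_q''(y)\ge c\,q^{2+\beta}-C_0q\ge1/\rho,$$
because $q>L$. So every $x\in J$ satisfies all the conditions defining $\mathcal B_3$ except possibly the last. As $J\cap\mathcal B_3=\emptyset$, we conclude that $|\varphi_q'|>1$ on $J$.

For $n\in\mathcal N'$, write $n=mq+b$ with $0\le b<q$. Then $m\ge nr/10$, and on $J$
$$\varphi_n'(x)=\sum_{0\le l<m}\varphi_q'(x+l\theta)+\varphi_b'(x_{mq}).$$
Here $|l\theta|\le r^5$, while $|\varphi_q''|\lesssim qr^{-3}\lesssim r^{-4}$ on $[x-r/4,x+r/4]$. So each term of the sum is within $1/2$ of $\varphi_q'(x)$. The last term is $O(qr^{-2})=O(r^{-3})$. Since $n\ge r^{-10}$, we obtain
$$|\varphi_n'|\gtrsim nr,\qquad|\varphi_n''|\lesssim nr^{-3}\qquad\text{on }J.$$
Lemma 5(ii) now allows $e_n=r^{-8}n^{-2}$ on $\mathcal N'$. These numbers sum to $O(r^2)=O(\Gamma^{-1})$. ∎

### Step 4. Conclusion

For $J=[u,u+\rho]$, the fundamental theorem of calculus gives
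$$\int_J\overline BW\,dx=\overline{B(u,\tau)}\int_JW\,dx+\int_J\overline{\partial_yB(y,\tau)}\Big(\int_y^{u+\rho}W\,dx\Big)dy.$$
By Cauchy–Schwarz in $\tau$, (6) and Lemma 8,
$$\Big\|\int_J\overline BW\,dx\Big\|_{L^1(K)}\lesssim\frac1h\Big(\sum_{j<h}g_z^*(u_j)^2\Big)^{1/2}\Big(\sum_ne_nf_z^*(u_n)^2\Big)^{1/2}.$$
Integrate in $z$, using Cauchy–Schwarz and the normalization. Then sum over the at most $1/\rho$ intervals $J$:
$$\int\|S\|_{L^1(K)}dz\lesssim\rho^{-1}h^{-1/2}\Gamma^{-1/2}\sqrt{\log(1/r)}.$$
The power of $r$ on the right is
$$-1-\varepsilon+\frac12\Big(\frac1{1+\gamma}-\varepsilon\Big)+\frac{1+\beta-3\varepsilon}2=\frac12\Big(\beta-\frac\gamma{1+\gamma}\Big)-3\varepsilon=2\varepsilon.$$
Together with (5), this proves Proposition 7 with $c=\varepsilon/4$. The proof of Theorem 3 is complete. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The roofs considered satisfy (R) with $\gamma=\gamma_+$ and $C_0$ large. In case (a), condition (A) holds with $\beta=\gamma_-$.

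For (b), Roth type maps are minimal and have full measure [MMY, Theorem B]. We use the following facts from [MMY, §§1.2.4 and 1.3.1], where $H_k$ denotes their $\|Q(k)\|$. There are decompositions into Rokhlin towers of intervals, indexed by a level $k$, together with numbers $H_k\to\infty$ and an integer $k_0$, such that for every $\delta>0$:

- the towers of level $k$ have height at most $H_k$ and width at most $C_\delta H_k^{-1+\delta}$;
- $H_{k+1}\le C_\delta H_k^{1+\delta}$;
- an orbit climbing a tower of level $k+k_0$ visits every floor of level $k$.

For large $n$, take the largest $k$ with $2H_{k+k_0}\le n$. An orbit segment of length $n$ climbs a full tower of level $k+k_0$. Hence, for every $\delta>0$, it meets every interval of length $C_\delta'n^{-1+\delta}$.

Apply this to a one-sided neighbourhood with exponent $\gamma_+$. We get $\omega_n\ge c_\delta\,n^{(1-\delta)(2+\gamma_+)}$. So (B) holds for every $\beta<\gamma_+$, and Theorem 3 applies. ∎

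*Proof of Corollary 2.* We use the classical special flow representation (see [Ko] and [KOZ, §§3–4]). The flow has no periodic orbits and admits a closed transversal meeting every non-fixed orbit. In the normalized flux coordinate, the return map is an aperiodic interval exchange. The set $\Sigma$ consists of the points whose orbits run into a saddle before returning.

On each side of such a point, the return time is a smooth function plus a passage time
$$\Theta(E)=\int_{\mathcal S\cap\{H=E\}}\zeta\,\frac{d\ell}{|\nabla H|}.$$
Here $\mathcal S$ is a sector of the saddle, on which we may take $H>0$, and $E$ is proportional to $d$. The function $\zeta$ is the area density times a smooth cutoff, so $\zeta(0)>0$. For a transversal segment there may also be sides on which the return time is smooth.

Let $m\ge3$ and $a=1-2/m$. By homogeneity,
$$\Theta(E)=E^{-a}I(E),\qquad I(E)=\int\zeta(E^{1/m}p)\,d\nu(p),$$
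where $\nu=d\ell/|\nabla H|$ on $\mathcal S\cap\{H=1\}$. In polar coordinates $d\nu=\frac1mH(e^{i\vartheta})^{-2/m}d\vartheta$. This measure is finite, because $H$ has only simple zeros on the unit circle. By dominated convergence, as $E\to0$, $I(E)$ has a positive limit, while $EI'(E)$ and $E^2I''(E)$ tend to $0$. Thus $\Theta''\asymp E^{-2-a}$.

For $m=2$, take $H=xy$. Then $\Theta(E)=\int_0^\infty\zeta(x,E/x)\,dx/x$, and
$$E^2\Theta''(E)=\int_0^\infty y\,\zeta_{yy}(E/y,y)\,dy\longrightarrow\zeta(0).$$

So a saddle of degree $m\ge2$ gives the exponent $1-2/m$. If all degrees are at least $4$, then $\gamma_-\ge1/2$. If all equal $3$, then $\gamma_-=\gamma_+=1/3$. In both cases Theorem 1(a) applies. The last assertion follows from Theorem 1(b). ∎
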